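\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}

\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\e}{{\bf e}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\cc}{{\mathfrak c}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Mon}{\mathrm{Mon}}
\newcommand{\Cliff}{\mathrm{Cliff}}
\newcommand{\Diag}{\mathrm{Diag}}
\newcommand{\Flip}{\mathrm{Flip}}
\newcommand{\Orth}{\mathrm{Orth}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\SW}{\mathrm{SWAP}}
\def\hs{\hfill $\square$\medskip}
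\def\pf{\noindent{\bf Proof:} }

\begin{document}

\title{The conjugacy class of the swap gate and the lattice of quantum gate sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Contents}\vskip.2in

Introduction

1. Classes of gates

2. Invariant tensors of the swap class

3. Distribution of traces and closed image of the singlet sector

4. Generic classes

5. Monomial classes

6. The lattice of classes

\vskip.3in
\centerline{\bf Introduction}
\medskip

In 1941 E.~Post listed all classes of Boolean functions closed under
composition [Po]. His list says exactly what can be built from any given set
of logic gates. S.~Aaronson, D.~Grier and L.~Schaeffer asked for the same
list for quantum gates on qubits, the ``quantum Post's lattice'', and noted
that the question was open even for gates on one and two qubits [AGS]. They
solved the problem for classical reversible gates. Grier and Schaeffer then
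laid down rules for the quantum problem and solved it inside the Clifford
group, where there are 57 classes [GS]. We give the complete list, under their
rules, for arbitrary unitary gates on any number of qubits.

Let $V=\C^2$. A {\it class} is a sequence $C=(C_n)$ of closed subgroups
$C_n\subset U(V^{\otimes n})$ such that

(1) $C_n$ contains the scalars and the permutations of the qubits;

(2) $C_n\otimes C_m\subset C_{n+m}$;

(3) ({\it ancilla rule}) if $g\in C_{n+m}$, $0\ne a\in V^{\otimes m}$, and
$g(\psi\otimes a)=u\psi\otimes a$ for all $\psi\in V^{\otimes n}$, then
$u\in C_n$.

\noindent Closedness, which is automatic for Clifford gates, means that a gate
which can be approximated counts as built. Every set of gates generates a
class. A {\it change of basis} is conjugation of every $C_n$ by
$w^{\otimes n}$, for a single $w\in U(2)$.

We name the classes that occur. Let $K$ be a closed subgroup of $PU(2)=SO(3)$.
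Then $\Loc(K)$ is formed by the permutations of qubits composed with tensor
products of one-qubit gates from $K$, and $\Sym(K)$ by the gates commuting with
$k^{\otimes n}$ for all $k\in K$. By $SO(2)$ we mean the diagonal subgroup.
$\Cliff$ is the class of Clifford gates, those normalizing the Pauli group. The
Pauli operators modulo phases form a vector space $\F_4^n$, on which a cube root
of unity acts as $X\to Y\to Z\to X$ in each qubit, and $\Cliff_4$ consists of
the Clifford gates that act $\F_4$-linearly.

Put $\T={\mathbb R}/\Z$ and $\e(t)=e^{2\pi it}$. The class $\Mon$ consists of
the monomial gates
$$[\pi,f]:\ |x\rangle\mapsto \e(f(x))\,|\pi x\rangle ,$$
where $\pi$ is a permutation of $\F_2^n=\{0,1\}^n$ and $f:\{0,1\}^n\to\T$. Such
an $f$ has a unique expansion $f=\sum_S f_S\,x_S$, where
$x_S=\prod_{j\in S}x_j$ and $f_S\in\T$. A {\it chain} is a sequence
$A=(A_1\supset A_2\supset\cdots)$ of closed subgroups of $\T$, and $D(A)$ is the
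set of $f$ with $f_S\in A_{|S|}$ for all $S\neq\emptyset$. The chain is
{\it tight} if
$$A_1=\{c: 2c\in A_2\}\quad\text{and}\quad 2A_k\subset A_{k+1}\ \text{ for all }k.$$
We define four families of gates $[\pi,f]$ with $f\in D(A)$ by a condition on
$\pi$:
$$\begin{array}{ll}
\Diag(A): & \pi\text{ is a permutation of the coordinates;}\\
\Flip(A): & \pi\text{ is a permutation of the coordinates followed by a translation;}\\
\Orth(A): & \pi\text{ is affine and its linear part preserves the dot product;}\\
\Aff(A): & \pi\text{ is affine.}
\end{array}$$

\noindent{\bf Theorem 0.1.} {\it Each of the following is a class, and every
class is obtained by a change of basis from exactly one of them:

(1) $\Sym(K)$ for $K=1$, $SO(2)$, $SO(3)$;

(2) $\Loc(K)$, one for each conjugacy class of closed subgroups $K\subset SO(3)$;

(3) $\Cliff$ and $\Cliff_4$;

(4) $\Mon$ and $\Mon\cap\Sym(SO(2))$;

(5) $\Diag(A)$ and $\Flip(A)$, for each chain $A$ with $A_2\neq0$;

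(6) $\Orth(A)$ and $\Aff(A)$, for each tight chain $A$.}

\vskip.1in

For example, $\sqrt{\SW}$ generates $\Sym(SO(3))$, the Toffoli and Fredkin gates
generate the two classes in (4), and CNOT with the $\pi/8$ gate generates
$\Aff(\Z_8,\Z_4,\Z_2,0,\ldots)$. There are countably many classes up to change
of basis. In contrast with the reversible case, infinitely many of them are not
finitely generated (Corollary 6.2). Call a set of gates {\it generic} if no
change of basis puts it inside $\Loc(SO(3))$, $\Mon$ or $\Cliff$. The top of the
lattice is described by a Galois correspondence:

\vskip.1in
\noindent{\bf Theorem 4.1.} {\it The generic classes are exactly the classes
$\Sym(K)$ with $K\subset SO(3)$ closed and connected.}
\vskip.1in

The method has points in common with the work of M.~Freedman, M.~Larsen and Z.~Wang on the
Jones representation [FLW]. They find the closure of a group generated by one
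conjugacy class of elements with two eigenvalues, working one irreducible sector
at a time. From density they compute the moments of the trace and obtain a
Gaussian law. Now every class of gates contains a two-eigenvalue conjugacy class
for free, that of the swap. Its eigenvalues have ratio $-1$, the ratio that
[FLW] must exclude, and $\Loc$, $\Mon$ and $\Cliff$ show why. We reverse their
last step. We compute the moments first, from the
invariants of the group generated by the swap class, and deduce density from the
Gaussian law. In the monomial case, conjugates of the swap supply the normal
forms that remove unwanted phases.

The closest earlier results are [AGS] and [GS], and we use both. The ideal of
invariants in Section 3 goes back to Jeandel [Je] and Ivanyos [Iv], who decide
whether given gates are dense in the full unitary group; see [KFG] for the best
bound. The latter two papers exclude finite groups by means of the
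classification of finite simple groups, which we do not need. Particular
symmetric gate sets are treated in [MLH] and [BSS]. There are also dichotomies
for computational complexity, for commuting two-qubit Hamiltonians [BMZ] and for
exact amplitudes [LM], but these do not determine which unitaries are generated.
Other borrowed ideas are credited where they occur. We do not treat qudits, nor
the finer lattice that results if ancillas are confined to the computational
basis.

\section{Classes of gates}

Let $\cc_n\subset\End(V^{\otimes n})$ be the complexified Lie algebra of $C_n$.
It is closed under adjoints.

\begin{lemma}\label{rules}
Let $C$ be a class.

(1) If $g\otimes h\in C$, then $g\in C$.

(2) If $g\in C$ and $g(\psi\otimes a)=u\psi\otimes a'$ for all $\psi$, where
$a,a'$ are unit vectors, then $u\in C$.

(3) If $x\in\cc_{n+m}$, and $x$ and $x^*$ preserve $V^{\otimes n}\otimes a$, then
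the restriction of $x$ to this space lies in $\cc_n$.
\end{lemma}

\pf For (1), take an eigenvector of $h$ as ancilla. For (2), apply
$g\otimes g^{-1}$ with ancillas $a,a'$ and then exchange the two ancillas. This
gives $u\otimes u^{-1}$, and (1) applies. For (3), exponentiate the
skew-Hermitian operators $x-x^*$ and $i(x+x^*)$. \hs

By (2), it makes no difference whether ancillas must return to their initial
state or only to a state independent of the input.

\begin{lemma}\label{areclasses}
$\Loc(K)$, $\Mon$, $\Cliff$ and $\Cliff_4$ are classes. So is $\Sym(K)$ if $K$ is
connected.
\end{lemma}

\pf Only the ancilla rule needs checking. Let $g(\psi\otimes a)=u\psi\otimes a$
with $\|a\|=1$. For every operator $x$ on $V^{\otimes n}$,
$$uxu^{-1}=\langle a|\,g(x\otimes1)g^{-1}\,|a\rangle .$$
If $g$ is monomial, this shows that $u$ normalizes the diagonal matrices. If $g$
is Clifford, it shows that $u$ is Clifford, and that the matrix of $u$ on Pauli
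operators modulo phases is a diagonal block of that of $g$. This settles
$\Cliff_4$ also. If $g\in\Loc(K)$, then $g$ moves none of the first $n$ qubits
into the ancilla, for otherwise $uxu^{-1}$ would be scalar for all $x$ acting on
that qubit. So $g=g_1\otimes g_2$ and $u$ is a multiple of $g_1$.

If $g\in\Sym(K)$ and $k\in SU(2)$ lies over $K$, then
$$\langle a|k^{\otimes m}|a\rangle\,u^{-1}k^{\otimes n}u
=\langle a|k^{\otimes m}|a\rangle\,k^{\otimes n}.$$
The scalar is nonzero for $k$ near $1$, and such $k$ generate $K$. (This argument
is in [MS].) \hs

\begin{lemma}\label{finitesub}
Every generic set of gates has a finite generic subset.
\end{lemma}

\pf The changes of basis $w$ that carry a given gate into one of the three
classes form a closed subset of $U(2)$. Apply compactness to each of the three
classes and take the union of the three finite sets. \hs

\section{Invariant tensors of the swap class}

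In this section and the next, $\Gamma$ is a finite generic set of gates. Let
$G_n$ be the group generated by the permutations of $n$ qubits and the gates of
$\Gamma$ applied to any of them. Let $H_n$ be the subgroup generated by the
conjugacy class of $\SW$ in $G_n$. It contains the symmetric group $S_n$, and
$H_n\otimes1\subset H_{n+1}$. If $\tau$ exchanges two blocks of $n$ qubits, then
\begin{equation}\label{comm}
g\otimes g^{-1}=(g\otimes1)\,\tau\,(g\otimes 1)^{-1}\,\tau .
\end{equation}
Hence $g\otimes g^{-1}\in H_{2n}$ for $g\in G_n$.

Put $V^+=V$ and $V^-=\bar V$. For a list of signs
$\epsilon=(\epsilon_1,\ldots,\epsilon_t)$, let
$V^\epsilon=\bigotimes_iV^{\epsilon_i}$; we call its factors {\it slots}. The
group $G_n$ acts diagonally on
$(V^\epsilon)^{\otimes n}=\bigotimes_i(V^{\epsilon_i})^{\otimes n}$. Define
$$\Y_\epsilon=\{T\in V^\epsilon:\ T^{\otimes n}\text{ is fixed by }H_n\text{ for all }n\}.$$
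By (\ref{comm}), a nonzero $T$ lies in $\Y_\epsilon$ if and only if $T^{\otimes n}$
is an eigenvector of all of $G_n$ for every $n$. This has two consequences. If
$T$ is a tensor product over two sets of slots, both factors lie in the
corresponding sets $\Y$. And if $\rho_\omega$ is the reduced density matrix of $T$
on a set $\omega$ of slots, then $\rho_\omega^{\otimes n}$ commutes with $G_n$. We
call $T\ne0$ {\it balanced} if $\rho_\omega$ is scalar whenever $|\omega|=1$.

\begin{thm}\label{pairs}
A balanced element of $\Y_\epsilon$ is a tensor product of maximally entangled
vectors on pairs of slots, each lying in $\Y_{+-}$, $\Y_{++}$ or $\Y_{--}$.
\end{thm}

We first rule out two kinds of structure. For $U\subset\End(V)$, let $U^{(n)}$ be
the sum of the $n$ copies of $U$ acting on single qubits.

\begin{lemma}\label{local}
There is no nonzero space $U$ of traceless operators such that $G_n$ normalizes
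$U^{(n)}$ for all $n$.
\end{lemma}

\pf We may replace $U$ by $U+U^*$. If $\dim U=1$, then $U^{(n)}$ generates the
algebra of diagonal matrices in some basis of $V$, and $\Gamma$ is monomial in
that basis. Otherwise $U^{(n)}$ generates the Lie algebra $\mathfrak{sl}_2^{\oplus n}$.
Then $G_n$ permutes its simple ideals, hence the factors of
$\End(V)^{\otimes n}$, and $\Gamma\subset\Loc(SO(3))$. \hs

\begin{lemma}\label{blocks}
Let $U_0=\C\cdot1$. There are no independent nonzero spaces $U_1,\ldots,U_r$ of
traceless operators, $r\ge1$, such that each $G_n$ permutes the spaces
$U_{a_1}\otimes\cdots\otimes U_{a_n}$, $0\le a_j\le r$, by conjugation.
\end{lemma}

\pf For a nonzero space $U$ of operators, let $w(U)=\|\sum u_i^*u_i\|$, where
$(u_i)$ is a basis orthonormal for the normalized trace. This number is
multiplicative in tensor products and invariant under unitary conjugation. It is
at least $1$, with equality only when $U$ is spanned by a unitary.

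Suppose $w(U_a)>1$ for all $a\geq1$, and let $U$ be the sum of those $U_a$, $a\ge 1$,
of least weight $w$. The tensor products of weight $w$ span $U^{(n)}$, contrary
to Lemma \ref{local}.

So some $U_a$ with $a\ge1$ are spanned by unitaries. These generate a closed
subgroup $E\neq1$ of $SO(3)$, and $G_n$ normalizes $E^n$. By Lemma \ref{local}
applied to its Lie algebra, $E$ is finite. If $E$ is icosahedral, $G_n$ permutes
the simple factors of $E^n$, and $\Gamma\subset\Loc(SO(3))$. Otherwise $E$ is
solvable. Let $E'$ be the last nontrivial term of its derived series, so that
$G_n$ normalizes $(E')^n$. If $E'$ is cyclic, $\Gamma$ is monomial in its
eigenbasis. If not, $E'$ is a four-group, and $\Gamma$ is Clifford in a suitable
basis. \hs

\noindent{\bf Proof of Theorem \ref{pairs}:} Following Rains [Ra], take a minimal
set $\omega$ of slots for which $\rho_\omega$ is not scalar. Then $|\omega|\ge2$ and
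$$\xi:=2^{|\omega|}\rho_\omega=1\otimes\cdots\otimes1+R,$$
where $R\ne0$ is traceless in every slot. Passing to $\bar T$ if necessary, we
assume that the first slot of $\omega$ has sign $+$.

Suppose $|\omega|\ge3$. Group the slots after the second into one, and let
$E_1,E_2,E_3$ be the smallest spaces with $\xi\in E_1\otimes E_2\otimes E_3$. We use
the center of a tensor, in the manner of Harrison [Ha]. Let $\mathcal Z(\xi)$ be the
set of $\varphi_1\in\End(E_1)$ such that $\varphi_1\xi=\varphi_2\xi=\varphi_3\xi$ for
some $\varphi_i\in\End(E_i)$, $i=2,3$. By minimality of $E_1$, the map
$\varphi_1\mapsto\varphi_1\xi$ is injective. The set $\mathcal Z(\xi)$ is an algebra,
and it is commutative because
$$\varphi_1\psi_1\xi=\varphi_1\psi_2\xi=\psi_2\varphi_3\xi=\varphi_3\psi_1\xi=\psi_1\varphi_1\xi .$$
The map above identifies it with $\bigcap_i\End(E_i)\xi$. Intersections of
subspaces commute with tensor powers, so
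$\mathcal Z(\xi^{\otimes n})=\mathcal Z(\xi)^{\otimes n}$.

The projection of $E_1$ onto $\C\cdot1$ along the traceless operators lies in
$\mathcal Z(\xi)$. Therefore the images of the primitive idempotents of
$\mathcal Z(\xi)$ are $U_0=\C\cdot1$ and certain traceless spaces $U_1,\ldots,U_r$,
where $r\geq1$ since $R\ne0$. The primitive idempotents of
$\mathcal Z(\xi)^{\otimes n}$ are the tensor products of these. As $G_n$ fixes
$\xi^{\otimes n}$, it permutes them, contrary to Lemma \ref{blocks}.

So $|\omega|=2$. By the singular value decomposition,
$R=\sum_{i=1}^3s_i\,\sigma_i\otimes\sigma_i'$, where $(\sigma_i)$ and $(\sigma_i')$ are
triples of anticommuting Hermitian involutions, and $1\ge s_1\ge s_2\ge s_3\ge0$,
$s_1>0$. Regard $\xi$ as a linear map $\Phi$ between the Euclidean spaces of Hermitian
operators of the two slots. Then $\Psi=\Phi\Phi^*$ has eigenvalue $1$ on the identity
and $s_i^2$ on $\sigma_i$, and $\Psi^{\otimes n}$ commutes with conjugation by $G_n$.

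If $s_1<1$, the $s_1^2$-eigenspace of $\Psi^{\otimes n}$ has the form $U^{(n)}$,
contrary to Lemma \ref{local}. If $s_1=1>s_2$, the fixed space of $\Psi^{\otimes n}$
is the diagonal algebra in the eigenbasis of $\sigma_1$, and $\Gamma$ is monomial.
Hence $s_1=s_2=1$. Then $\rho_\omega$ is supported on the common fixed space of
$\sigma_1\otimes\sigma_1'$ and $\sigma_2\otimes\sigma_2'$, which is a line. So $T$ is the
product of a maximally entangled vector on $\omega$ and a balanced vector on the
other slots, and we finish by induction. \hs

\section{Distribution of traces and closed image of the singlet sector}

Let $n$ be even and let $\Sigma_n\subset V^{\otimes n}$ be the space of
$SU(2)$-invariant vectors, the {\it singlets}. It is spanned by real vectors. By
Schur--Weyl duality it is the irreducible $S_n$-module with diagram $[n/2,n/2]$,
and this module occurs only once in $V^{\otimes n}$. Its dimension is a Catalan
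number, at least $2^n/(n+1)^2$. An operator is {\it supported on} $\Sigma_n$ if it
preserves $\Sigma_n$ and vanishes on $\Sigma_n^\perp$.

\begin{thm}\label{singlet}
For all large even $n$, the Lie algebra of $\overline{H_n}$ contains every real
antisymmetric operator supported on $\Sigma_n$.
\end{thm}

The {\it singlet sector} $W_n$ is the $H_n$-module generated by $\Sigma_n$. Since
$\Sigma_n$ has multiplicity one, $W_n$ is irreducible. Let $L$ be the compact group
of $u\in SU(2)$ such that $u^{\otimes n}$ commutes with $H_n$ for all $n$. It acts
trivially on $W_n$.

We say we are in the {\it real case} if $\Y_{++}$ has a balanced element, and in
the {\it complex case} otherwise. A balanced element of $\Y_{++}$ amounts, up to a
scalar, to an antiunitary map $J:v\mapsto u\bar v$, $u\in SU(2)$, such that
$J^{\otimes n}$ commutes with $H_n$ for all $n$. On $\Sigma_n$ the map $J^{\otimes n}$
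is complex conjugation. So it preserves $W_n$ and has square $1$ there, and $H_n$
acts through the orthogonal group $O(W_n)$ of this real structure.

Let $m_a=a!$ in the complex case and $m_a=1\cdot3\cdots(2a-1)$ in the real case.

\begin{proposition}\label{moments}
Fix $a\geq1$. For all large even $n$,
$$\int_{\overline{H_n}}|\tr(h|W_n)|^{2a}\,dh=m_a.$$
\end{proposition}

\pf Let $\epsilon$ consist of $a$ signs $+$ and $a$ signs $-$. The integral is the
dimension of the space $N_n$ of $H_n$-fixed vectors in
$W_n^{\otimes a}\otimes\bar W_n^{\otimes a}\subset(V^\epsilon)^{\otimes n}$. For large
$n$ it is at least $m_a$, the corresponding number for $U(W_n)$ or $O(W_n)$ [Wl].
We prove the opposite inequality in three steps.

The balanced elements of $\Y_{+-}\subset\End(V)$ are the nonzero multiples of
elements of $L$. Any two balanced elements of $\Y_{++}$, or of $\Y_{--}$, differ by
such an element acting on one slot. By Theorem \ref{pairs}, the balanced unit
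vectors of $\Y_\epsilon$ therefore form at most $m_a$ orbits of the compact group
$M=U(1)\times L^{2a}$, one for each permissible pairing of the slots. Choose
representatives $T_1,\ldots,T_m$. Let $O_i$ be the orbit of $T_i$ under the
complexification $M_\C$, and let $\mathfrak a\subset\C[V^\epsilon]$ be the ideal of
$\bigcup O_i$.

Let $F_n$ be the space of all $H_n$-fixed vectors in $(V^\epsilon)^{\otimes n}$. These
are symmetric tensors, as $S_n\subset H_n$. Let $I_n$ be the space of polynomials of
degree $n$ that annihilate $F_n$. Since $F_{n+1}\subset F_n\otimes V^\epsilon$, the sum
$I=\bigoplus I_n$ is an ideal. It is $M_\C$-stable, its zero set is $\Y_\epsilon$, and
$I\subset\mathfrak a$.

\smallskip
{\it Step 1: there is a homogeneous $L^{2a}$-invariant polynomial $q$ with
$q\,\mathfrak a\subset I$ and $q(T_i)\neq0$ for all $i$.}

Fix $T=T_i$. Choose one slot from each of its pairs and write
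$V^\epsilon=V'\otimes V''$ accordingly. Every vector is $(h\otimes1)T$ for a unique
$h\in\End(V')$. This vector is tangent at $T$ to the scheme defined by $I$ exactly
when, for every $n$, the sum of the $n$ copies of $h$ commutes with $H_n$ on
$(V')^{\otimes n}$. The condition is preserved by $h\mapsto h^*$. If $h$ is Hermitian
and satisfies it, then $(e^{ish}\otimes1)T$ is a path of balanced unit vectors in
$\Y_\epsilon$, and so stays in $MT$. Hence the tangent space of the scheme at $T$ is
that of its smooth subvariety $O_i$. The two then have the same local ring at $T$,
so $I$ and $\mathfrak a$ have the same localization at $T$.

It follows that the homogeneous $M_\C$-stable ideal
$\mathfrak b=\{p:p\,\mathfrak a\subset I\}$ has no zero on the orbit $L_\C^{2a}T$. This
orbit is closed by the Kempf--Ness theorem [KN], because the moment map vanishes at
a balanced vector. So some element of $\mathfrak b$ equals $1$ on the orbit. Averaging
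over $L^{2a}$ and taking a homogeneous component gives an invariant
$q_i\in\mathfrak b$ with $q_i(T_i)\ne0$. A general linear combination of powers of the
$q_i$, all of one degree $r$, is the required $q$.

\smallskip
{\it Step 2: for $f\in N_n$, let $\partial f\in(V^\epsilon)^{\otimes(n-r)}$ be the
contraction of $f$ with $q$. Then $\dim\partial N_n\le m$.}

Since $q\,\mathfrak a\subset I$, the tensor $\partial f$ is annihilated by
$\mathfrak a_{n-r}$. So it is a linear combination of tensors $T^{\otimes(n-r)}$ with
$T\in\bigcup O_i$. It is also fixed by $L^{2a}$, as $f$ and $q$ are. Averaging over
$L^{2a}$, we see that it lies in the span of the averages of the $m$ tensors
$T_i^{\otimes(n-r)}$.

\smallskip
{\it Step 3: $\partial$ is injective on $N_n$ for large even $n$.}

Suppose $f_n\in N_n$ are unit vectors with $\partial f_n=0$ for infinitely many $n$.
We apply the quantum de Finetti theorem for symmetric vectors [HM]. Along a
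subsequence, for every $k$, the reduced density matrix of $f_n$ on $k$ factors
$V^\epsilon$ converges to
$$\int(|T\rangle\langle T|)^{\otimes k}\,d\mu(T),$$
where $\mu$ is a probability measure on the unit sphere of $V^\epsilon$. These matrices
are supported on $F_k$, so $\mu$ is carried by $\Y_\epsilon$. Taking $k=r$ gives
$\int|q|^2d\mu=0$.

The reduced density matrix of $f_n$ on the $i$th copy $(V^{\epsilon_i})^{\otimes n}$
commutes with $H_n$. By Schur's lemma it is the normalized projection onto $W_n$ or
$\bar W_n$, so its entropy is at least $n-2\log_2(n+1)$ bits. By symmetry and
subadditivity, its marginal on two qubits has entropy tending to $2$, and so tends
to the scalar $1/4$. The limit of this marginal is also
$\int\rho_i(T)^{\otimes2}d\mu$. Taking the trace against $\SW$ gives
$\int\tr\rho_i(T)^2\,d\mu=1/2$. This is the least value that the integrand can take,
so $\rho_i(T)$ is scalar almost everywhere. Thus $\mu$ is carried by $\bigcup MT_i$,
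where $q$ has no zero. This is a contradiction.

Steps 2 and 3 give $\dim N_n\le m\le m_a$. \hs

The numbers $m_a$ are the moments of $|z|^2$ for a standard complex or real Gaussian
$z$, and they determine its law. So the law of $\chi_n(h)=|\tr(h|W_n)|^2$ converges
weakly to a measure without atoms. In [FLW, Section 5] such a limit is a consequence
of density. For us it excludes finite groups, by the averaging over Galois conjugates
familiar from the work of Burnside and Thompson on zeros of characters.

\begin{lemma}\label{infinite}
For all large even $n$, the image of $H_n$ in $PU(W_n)$ is infinite.
\end{lemma}

\pf The entries of the gates in $\Gamma$ and their complex conjugates generate a
finitely generated field, over which $H_n$ and $W_n$ are defined. The algebraic
numbers in it form a number field $F$, of degree $d$ say, independent of $n$.

Suppose the image $Q$ is finite. Then $\chi_n$ is the character of $Q$ on $\End(W_n)$,
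so its values are algebraic integers of $F$. Each Galois conjugate of $\chi_n(h)$ has
the form $\chi_n(h^j)$ and is non-negative. The average of $\chi_n$ over $Q$ is $1$, so
the average of $\mathrm{Tr}_{F/{\mathbb Q}}\,\chi_n$ is $d$. On at least half of $Q$,
therefore, $\chi_n$ takes values in the set of totally non-negative integers of $F$ of
trace at most $2d$. This set is finite and independent of $n$. As the limiting law has
no atoms, this can happen for only finitely many $n$. \hs

\noindent{\bf Proof of Theorem \ref{singlet}:} We first use Larsen's alternative [Ka].
In the complex case $m_2=2$ says that $\mathfrak{sl}(W_n)$ is an irreducible
$H_n$-module. In the real case $m_2=3$ says the same of
$\mathfrak{so}(W_n)=\wedge^2W_n$. By Lemma \ref{infinite}, the Lie algebra of
$\overline{H_n}$ gives a nonzero submodule. So it has a unique simple ideal
$\mathfrak s$ acting nontrivially on $W_n$, and $\mathfrak s$ maps isomorphically onto
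$\mathfrak{su}(W_n)$ or $\mathfrak{so}(W_n)$ respectively. Note that $H_n$ normalizes
$\mathfrak s$. It remains to show that $\mathfrak s$ vanishes on $W_n^\perp$.

Let $N=\dim W_n$. For large $n$, every nontrivial irreducible $\mathfrak s$-module other
than $W_n$ and $\bar W_n$ has dimension at least $N(N-1)/2>2^n$. Let $W$ be $W_n$ or
$\bar W_n$. The $W$-isotypic part of $V^{\otimes n}$ is the $H_n$-module $W\otimes U$,
where $U=\mathrm{Hom}_{\mathfrak s}(W,V^{\otimes n})$. As in [FLW, Theorem 1.4], we show
that the generating class acts trivially on the second factor.

The restriction of $W$ to $S_3$ contains the trivial and the two-dimensional
representations, since that of $\Sigma_n$ does. If $S_3$ acted nontrivially on $U$, then
$W\otimes U$ would contain the sign representation. This is impossible because
$\wedge^3V=0$. So the swap acts trivially on $U$, and $W\otimes U$ contains $\dim U$
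copies of the $S_n$-module $\Sigma_n$. There is only one copy in $V^{\otimes n}$, and it
lies in $W_n$. Hence $\mathfrak s$ acts nontrivially only on $W_n$. \hs

\section{Generic classes}

\begin{thm}\label{generic}
The generic classes are exactly the classes $\Sym(K)$ with $K\subset SO(3)$ closed and
connected.
\end{thm}

Each $\Sym(K)$ contains $\sqrt{\SW}$. This gate is unchanged by a change of basis and
lies in none of $\Loc(SO(3))$, $\Mon$, $\Cliff$, so it is generic. For the converse, let
$C$ be a generic class. By Lemma \ref{finitesub}, Theorem \ref{singlet} applies to a
subset $\Gamma$ of $C$.

\begin{lemma}\label{allsinglet}
For every even $m$, $\cc_m$ contains all operators supported on $\Sigma_m$.
\end{lemma}

\pf Take orthonormal real vectors $b,b'\in\Sigma_l$, with $l$ large. Let $x$ be real
symmetric and $y$ real antisymmetric, both supported on $\Sigma_m$. The operators
$$x\otimes(|b\rangle\langle b'|-|b'\rangle\langle b|),\qquad
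y\otimes(|b\rangle\langle b|+|b'\rangle\langle b'|)$$
are real, antisymmetric and supported on $\Sigma_{m+l}$, so they lie in $\cc_{m+l}$. With
the ancilla $b+ib'$, Lemma \ref{rules}(3) gives $ix,y\in\cc_m$. \hs

Let $\Omega$ be a unit vector in $\Sigma_2$, so that
$\SW=1-2|\Omega\rangle\langle\Omega|$. We use the five-dimensional space $\Sigma_6$ as a
control register. Let $\mathfrak l$ be the simple Lie algebra of traceless operators
supported on it, with matrix units $E_{ij}$, and put
$$\B_n=\{x\in\End(V^{\otimes n}):\ x\otimes\mathfrak l\subset\cc_{n+6}\}.$$

\begin{lemma}\label{algebra}
$\B_n$ is a unital $*$-algebra whose unitary group is $C_n$. Moreover
$\B_n\otimes\B_m\subset\B_{n+m}$, and Lemma \ref{rules}(3) holds with $\B$ in place of
$\cc$.
\end{lemma}

\pf Clearly $\B_n$ is a subspace closed under adjoints and normalized by $C_n$, and
$\B_n\otimes 1\subset\B_{n+1}$. It contains $1$ by Lemma \ref{allsinglet}. Hence for any
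$x$, the set of $\eta\in\mathfrak l$ with $x\otimes\eta\in\cc_{n+6}$ is an ideal, and
$x\in\B_n$ as soon as this ideal is nonzero. The identity
$$[x\otimes E_{12},\,y\otimes E_{23}]=xy\otimes E_{13}$$
now shows that $\B_n$ is an algebra. The statement on tensor products follows, and the
last statement follows by applying Lemma \ref{rules}(3) to $x\otimes\eta$.

Applying that lemma to $x\otimes(E_{11}-E_{22})$, with the first basis vector of
$\Sigma_6$ as ancilla, gives $\B_n\subset\cc_n$. Each unitary in $\B_n$ is the exponential
of a skew-Hermitian element of $\B_n$, so it lies in $C_n$.

Conversely, $|\Omega\rangle\langle\Omega|\otimes\mathfrak l$ is supported on $\Sigma_8$. So
$\B_n$ contains the swaps, hence all permutations and all their conjugates under $C_n$.
By (\ref{comm}), $g\otimes g^{-1}\in\B_{2n}$ for $g\in C_n$. Taking an eigenvector of
$g^{-1}$ as ancilla gives $g\in\B_n$. \hs

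\noindent{\bf Proof of Theorem \ref{generic}:} For $N\ge n$ of the same parity, let
$\iota_n:V^{\otimes n}\to V^{\otimes N}$ be the map
$\psi\mapsto\psi\otimes\Omega^{\otimes(N-n)/2}$. If $m\equiv n \pmod 2$, let $\Mor(n,m)$ be
the set of maps $\iota_m^*x\,\iota_n$, with $x\in\B_N$ and $N$ arbitrary. Otherwise let
$\Mor(n,m)=0$. We can increase $N$ by tensoring $x$ with the identity. Also $\B_N$ contains
$\iota_n\iota_n^*$ and the permutations. It follows that these sets are vector spaces,
closed under composition, tensor product and adjoint, and that they contain the identities,
$\SW$ and $\Omega$. Lemma \ref{algebra}, applied to $\iota_n\iota_n^*x\,\iota_n\iota_n^*$,
gives $\Mor(n,n)=\B_n$.

By Tannaka--Krein duality [Wo], a system of spaces with these properties is the system of
intertwiners between the tensor powers of $V$ for some closed subgroup of $SU(2)$. Hence
$C=\Sym(K)$ for a closed subgroup $K\subset SO(3)$.

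Let $K^0$ be its identity component, and let $u\in\Sym(K^0)$. Every irreducible
representation of $K$ occurs in an even tensor power of $V$. Its multiplicity is unbounded,
because $\dim\Sigma_4=2$. So for some even $m$ there is a $K^0$-fixed $a\in V^{\otimes m}$
whose translates $ka$, $k\in K/K^0$, are orthonormal. Let $p$ be the projection onto their
span. The gate
$$\sum_{k\in K/K^0}k^{\otimes n}u\,(k^{\otimes n})^{-1}\otimes|ka\rangle\langle ka|\;+\;1\otimes(1-p)$$
commutes with $K$, and yields $u$ with the ancilla $a$. Thus $C=\Sym(K^0)$. \hs

\section{Monomial classes}

\begin{thm}\label{monomial}
After a diagonal change of basis, a class contained in $\Mon$ is one of the following:
$\Mon$ or $\Mon\cap\Sym(SO(2))$; $\Diag(A)$ or $\Flip(A)$ for a chain $A$; $\Orth(A)$ or
$\Aff(A)$ for a tight chain $A$. All of these are classes.
\end{thm}

Every $D(A)$ is closed under fixing variables, identifying variables, and replacing $x_j$
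by $1-x_j$. If $2A_k\subset A_{k+1}$ for all $k$, it is also closed under replacing $x_j$ by
$x_j\oplus y=x_j+y-2x_jy$, and hence under all affine substitutions. So the four families
consist of groups, and only the ancilla rule is in question.

\begin{proposition}\label{closed}
$\Diag(A)$ and $\Flip(A)$ are classes. If $A$ is tight, so are $\Orth(A)$ and $\Aff(A)$.
\end{proposition}

\pf Let $g=[\pi,f]$ belong to one of these families and let
$g(\psi\otimes a)=u\psi\otimes a$. By Lemma \ref{areclasses}, $u=[\pi',f']$ is monomial. Write
$$\pi(x,y)=(M_{11}x+M_{12}y+b,\ M_{21}x+M_{22}y+b'),$$
and let $\Delta$ be the support of $a=\sum a(y)|y\rangle$. For each $x$, the map $\pi$ carries
$\{x\}\times\Delta$ onto $\{\pi'x\}\times\Delta$. So $\pi'$ is affine with linear part $M_{11}$,
and
\begin{equation}\label{phase}
\e(f(x,y))\,a(y)=\e(f'(x))\,a(M_{21}x+M_{22}y+b')\qquad(y\in\Delta).
\end{equation}
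For $\Diag(A)$ and $\Flip(A)$, the invertible block $M_{11}$ of a permutation matrix is itself
a permutation matrix, and $M_{12}=M_{21}=0$. Then $f'$ differs by a constant from
$f(\cdot,y)$, and we are done.

Now let $A$ be tight, and let $N$ be the span of the differences of elements of $\Delta$. Then
$M_{12}N=0$, $M_{22}N=N$, and the image of $M_{21}$ lies in $N$. Suppose the linear part of
$\pi$ is orthogonal. Since $(x,0)$ is perpendicular to $0\times N$, the vector $M_{21}x$ is
perpendicular to $N$. Hence $M_{21}x\cdot M_{21}x'=0$ for all $x,x'$, and $M_{11}$ is
orthogonal.

It remains to show that $f'\in D(A)$. Fix $j$ and $y_0\in\Delta$, and choose $y_1\in\Delta$
with $M_{22}y_1=M_{22}y_0+M_{21}e_j$. The function $F(x,t)=f(x,y_t)$, $t\in\{0,1\}$, lies in
$D(A)$. For $x_j=0$, equation (\ref{phase}) gives
$$f'(x+e_j)-f'(x)=F(x+e_j,1)-F(x,0)+\kappa=F(x+e_j,0)-F(x,1)-\kappa,$$
where $\e(\kappa)=a(y_1)/a(y_0)$. By the first equality, $f'$ and $F(x,x_j)$ have the same
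coefficient at each $S\ni j$ with $|S|\ge2$. Adding the two expressions at $x=0$ gives
$2f'_{\{j\}}=2F_{\{j\}}+F_{\{j,t\}}\in A_2$. By tightness $f'_{\{j\}}\in A_1$. \hs

For the rest of the section, let $C\subset\Mon$ be a class. If $\pi$ leaves some bits unchanged
when they have given values, the ancilla rule lets us fix those bits in $[\pi,f]\in C$. Let $D$
be the set of $f$ with $[1,f]\in C$, and let $A_k=\{c:\ c\,x_1\cdots x_k\in D\}$. Setting a
variable to $1$ shows that $A$ is a chain. Each term $f_Sx_S$ of $f$ is an alternating sum of
functions obtained from $f$ by setting variables to $0$. Hence $D=D(A)$.

Let $\Pi$ be the set of $\pi$ having a {\it lift} $[\pi,f]\in C$. Conjugation by a lift shows
that $D\circ\pi=D$. A diagonal change of basis alters neither $A$ nor $\Pi$. The set $\Pi$ is
closed under composition, adding bits, permuting bits, and removing ancilla bits that return to
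their initial values. Such sets are classified in [AGS]. For even $m$, let $R_m$ be the map on
$m$ bits that complements strings of odd weight and fixes strings of even weight (it is called
$T_m$ there). We need the following part of the classification.

\begin{thm}[{[AGS]}]\label{ags}
One of the following holds.

(a) Every $\pi\in\Pi$ is a permutation of coordinates followed by a translation.

(b) Every $\pi\in\Pi$ is affine with orthogonal linear part, and $R_6\in\Pi$.

(c) Every $\pi\in\Pi$ is affine, and $\Pi$ contains $(x,y,z)\mapsto(x,y\oplus x,z\oplus x)$.

(d) $\Pi$ is the set of permutations preserving Hamming weight, or it contains all permutations
preserving Hamming weight modulo $l$, for some $l\ge2$.

\noindent With ancilla bits, $R_4$ generates all orthogonal linear maps and CNOT generates all
invertible affine maps.
\end{thm}

The difficulty is that a lift may carry phases that do not lie in $D$. We treat the four cases in
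turn.

\begin{lemma}\label{casea}
In case (a), $C$ is $\Diag(A)$ or, after a diagonal change of basis, $\Flip(A)$.
\end{lemma}

\pf Let $g=[\pi,f]\in C$, where $\pi$ is translation by $v$. Fix $j$ and write $f=f(s,z)$, with
$s=x_j$. Let $g'$ be the same gate with qubit $j$ replaced by a new qubit $s'$. Then $h=g'^{-1}g$
adds $v_j$ to $s$ and $s'$, leaves $z$ unchanged, and has phase $f(s,z)-f(s'\oplus v_j,z)$. Setting
$z=0$ gives a gate $h_0\in C$, and $h_0^{-1}h$ is diagonal. Setting $s'=v_j$ in it shows that
$$f(s,z)-f(0,z)-f(s,0)+f(0,0)\in D.$$
So $f_S\in A_{|S|}$ whenever $|S|\ge2$. Up to a diagonal gate of $C$, then, $g$ is a tensor product
of one-qubit gates, and these lie in $C$ by Lemma \ref{rules}(1). If $C_1$ is diagonal, $C=\Diag(A)$.
Otherwise a diagonal change of basis puts $X$ in $C_1$, and $C=\Flip(A)$. \hs

\begin{lemma}\label{reflection}
If $R_m\in\Pi$, then $C$ contains a lift $[R_m,f]$ such that $f=0$ on strings of even weight and
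$f(\bar x)=-f(x)$, where $\bar x$ is the complement of $x$.
\end{lemma}

\pf For $w\in\F_2^{m+1}$ of even weight, put $r_w(x)=x+(w\cdot x)w$. Let $w=(1,\ldots,1,1,0)$ and
$w'=(1,\ldots,1,0,1)$. Both $r_w$ and $r_{w'}$ are copies of $R_m$, while $r_{w+w'}$ swaps the last two
bits. As $w\cdot w'=1$, we have $r_w=r_{w'}r_{w+w'}r_{w'}$. If $g$ lifts $r_{w'}$, the conjugate
$g^{-1}\,\SW\,g$ therefore lifts $r_w$. Like the swap, it is an involution, and it fixes each basis
vector whose line it preserves. Now set the last bit to $0$. \hs

We record three uses of the permutation matrix $R_4$. With the ancillas $|00\rangle+|11\rangle$ and
$|01\rangle+|10\rangle$ on its last two qubits, it yields $\SW$ and $\SW\cdot(X\otimes X)$ respectively.
Followed by the swap of the first two qubits, it maps
\begin{equation}\label{encoded}
(x,0,t,t)\mapsto(x,0,t\oplus x,t\oplus x).
\end{equation}

\begin{lemma}\label{caseb}
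In case (b), $C=\Orth(A)$ after a diagonal change of basis.
\end{lemma}

\pf We first show that $R_4\in\Pi$. Let $g=[R_6,f]$ be as in Lemma \ref{reflection}, acting on
$(x,y)\in\F_2^4\times\F_2^2$. Let $p(x)\in\{0,1\}$ be the parity of $x$, and write
$$f(x,t,t)=p(x)\big(\varphi(x)+t\,\eta(x)\big).$$
Let $g'$ be the same gate acting on $(x',y)$, where $x'$ is new. The underlying permutations of $g$ and
$g'$ commute, so the phases of $g'g$ and $gg'$ differ by an element of $D$. At $y=(1,1)$ the difference
is $p(x)p(x')(\eta(x)-\eta(x'))$. Setting $x'=(s,0,0,0)$ and $\eta_0=\eta(1,0,0,0)$, we find that
$$\delta(x,s)=s\,p(x)\big(\eta(x)-\eta_0\big)\in D.$$
So $[R_6,f-\delta(x,y_1)]\in C$. This gate fixes $|x\rangle|tt\rangle$ if $p(x)=0$, and sends it to
$\e(\varphi(x))|\bar x\rangle\otimes\e(t\eta_0)|\bar t\bar t\rangle$ if $p(x)=1$. An eigenvector of
$|tt\rangle\mapsto\e(t\eta_0)|\bar t\bar t\rangle$, used as ancilla, gives a lift of $R_4$.

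Now let $[R_4,f]$ be as in Lemma \ref{reflection}. The four equations
$\beta_i-\sum_{j\ne i}\beta_j=f(e_i)$ have a nonsingular matrix, so they have a solution in $\T$. For
$d=[1,\sum\beta_ix_i]$ we then have $[R_4,f]=d^{-1}R_4\,d$. Since $d$ is a tensor product, a suitable
ancilla on the last two qubits yields $\SW\cdot[1,(\beta_1-\beta_2)(x_1-x_2)]$. Hence
$\beta_1-\beta_2\in A_1$, and likewise for the other pairs. After conjugating by a diagonal gate of $C$,
we may assume that all $\beta_i$ are equal. A diagonal change of basis then puts the permutation matrix
$R_4$ in $C$.

It follows that $X\in C$. By Theorem \ref{ags}, $C$ contains the permutation matrix of every affine map
with orthogonal linear part. So $C=\Orth(A)$. \hs

\begin{lemma}\label{casec}
In case (c), $C=\Aff(A)$ after a diagonal change of basis.
\end{lemma}

\pf Let $g$ lift $(x,y,z)\mapsto(x,y\oplus x,z\oplus x)$. Setting $x=0$ gives a diagonal gate of $C$.
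Dividing by it, we may assume that $g$ is the identity when $x=0$. Let $f(y,z)$ be its phase when $x=1$,
and let $g'$ be the same gate with a new qubit $y'$ in place of $y$. In $g'^{-1}g$, set $z=0$. The result
is the identity when $x=0$. When $x=1$, it complements $y$ and $y'$ with phase $f(y,0)-f(\bar y',0)$, so it
is a tensor product of two antidiagonal one-qubit gates.

Take an eigenvector of the second as ancilla. This gives a controlled-$v$ gate with $v$ antidiagonal. After
a diagonal change of basis, $v=\e(c)X$. The ancilla $|0\rangle+|1\rangle$ on the target shows that
$c\in A_1$. Hence CNOT lies in $C$, and $C=\Aff(A)$ by Theorem \ref{ags}. \hs

\begin{lemma}\label{tight}
In cases (b) and (c), the chain $A$ is tight.
\end{lemma}

\pf By the last two lemmas we may assume $R_4\in C$. This map replaces $x_1$ by
$x_2\oplus x_3\oplus x_4$. Apply it to $c\,x_1z_1\cdots z_{k-1}$, where $c\in A_k$ and the $z_i$ are further
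variables, and set $x_4=0$. The top coefficient shows that $2c\in A_{k+1}$.

Next let $\gamma\in A_2$, and precede (\ref{encoded}) by the phase $\gamma xt$. The resulting gate acts on
the span of the vectors $|0tt\rangle$ as the identity if $x=0$, and with eigenvalues $\pm\e(\gamma/2)$ if
$x=1$. Using the two eigenvectors as ancillas shows that both solutions of $2c=\gamma$ lie in $A_1$. (This
kind of phase catalysis is well known; see [Am].) \hs

\begin{lemma}\label{cased}
In case (d), $C$ is $\Mon\cap\Sym(SO(2))$ or $\Mon$.
\end{lemma}

\pf Fix $k\geq1$ and an odd number $N\geq3$. For $\sigma\in S_N$, consider the map of
$(x,y)\in\F_2^k\times\F_2^N$ that permutes the coordinates of $y$ by $\sigma$ if $x=(1,\ldots,1)$, and does
nothing otherwise. It preserves weight, so it has a lift $g_\sigma\in C$. An $N$-cycle is conjugate to its
square, so it is the commutator of some $\sigma,\sigma'\in S_N$.

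The commutator of $g_\sigma$ and $g_{\sigma'}$ is the identity when $x\ne(1,\ldots,1)$, since there both gates
are diagonal. When $x=(1,\ldots,1)$, it permutes the lines of the $N$ strings $y$ of weight one cyclically. By
[FLW, Lemma 1.2], its eigenvalues then include a coset of the $N$th roots of unity. Using the eigenvectors as
ancillas, we get $1/N\in A_k$. Hence $A_k=\T$ for all $k$, and $C$ consists of all $[\pi,f]$ with $\pi\in\Pi$.

If $\Pi$ preserves weight, then $C=\Mon\cap\Sym(SO(2))$. Otherwise take $l$ as in Theorem \ref{ags}, and choose
strings $y_j$ of length $l-1$ and weight $j$, for $0\le j<l$. Let $\pi$ be any permutation of $\F_2^n$. The map
$(x,y_j)\mapsto(\pi x,\,y_{j+|x|-|\pi x|})$, with indices modulo $l$ and extended by the identity, preserves
weight modulo $l$. With the ancilla $\sum_j|y_j\rangle$ it yields $\pi$. So $C=\Mon$. \hs

Theorem \ref{monomial} follows from these lemmas, Proposition \ref{closed} and Lemma \ref{areclasses}.

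\section{The lattice of classes}

The last ingredient is the classification of Clifford classes. In [GS] the gates of $\Cliff_4$ are called
egalitarian.

\begin{thm}[{[GS]}]\label{gs}
There are exactly 57 classes contained in $\Cliff$. Apart from $\Cliff$ and $\Cliff_4$, each of them is
contained in $\Loc(SO(3))$ or is monomial in the eigenbasis of $X$, $Y$ or $Z$.
\end{thm}

\noindent{\bf Proof of Theorem 0.1:} The entries of the list are classes by Lemma \ref{areclasses} and
Proposition \ref{closed}. Let $C$ be any class. If it is generic, it is of type (1) by Theorem \ref{generic}.
Otherwise we may assume that it lies in $\Loc(SO(3))$, $\Mon$ or $\Cliff$. In the first case, Lemma
\ref{rules}(1) shows that $C=\Loc(K)$, where $K$ is the image of $C_1$. In the second, Theorem \ref{monomial}
applies; the classes $\Diag(A)$ and $\Flip(A)$ with $A_2=0$ are of type (2). In the third, Theorem \ref{gs}
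shows that $C$ is of type (3) or falls under one of the first two cases.

It remains to show that no change of basis relates two entries. Those of type (1) are the generic ones, and
those of type (2) are the ones inside $\Loc(SO(3))$. In type (3), the group $C_1$ is octahedral or tetrahedral
modulo scalars, so these two classes are not monomial in any basis. Within each of the types (1), (2), (3), the
group $C_1$ distinguishes the entries.

Consider an entry of type (4), (5) or (6) with $A_2\ne0$. It contains $[1,cx_1x_2]$ for some $c\neq0$. If
$\sigma$ is a non-diagonal Hermitian operator on $V$, this gate conjugates $\sigma\otimes1$ to
$\sigma\otimes|0\rangle\langle0|+\sigma'\otimes|1\rangle\langle1|$ with $\sigma'\ne\sigma$, which does not commute
with $1\otimes\sigma$. So the class is monomial only in the standard basis, up to order and phases. A change of
basis between two such entries is therefore monomial. It preserves $A$ and $\Pi$, and these distinguish the
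entries.

Two entries remain, $\Orth(A)$ and $\Aff(A)$ with $A=(\Z_2,0,\ldots)$. They are monomial in the eigenbasis of $X$
as well, so they differ from those just considered. Only the second contains a two-qubit gate outside
$\Loc(SO(3))$. \hs

As a check, we can count the classes inside $\Cliff$ that Theorem 0.1 predicts. There are 30 of type $\Loc$, one
for each subgroup of the octahedral group. Allowing for the three Pauli axes, there are 6 of type $\Diag$, 9 of
type $\Flip$, 4 of type $\Orth$ and 6 of type $\Aff$. With $\Cliff$ and $\Cliff_4$, the total is 57.

The tight chains are easy to list. One has $A_k=\T$ for all $k$. In the others, $A_k$ is cyclic of order $N_k$,
where $N_1=2N_2$ and each $N_{k+1}$ is $N_k$ or $N_k/2$. Every chain is eventually constant, so the list in
Theorem 0.1 is countable.

\begin{corollary}
A class is generated by finitely many gates unless it is of type (5) with all $A_k\ne0$, or of type (6) with all
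$A_k$ of finite even order. These exceptions are not finitely generated.
\end{corollary}

\pf Closed subgroups of $U(2)$ and of $\T$ are topologically finitely generated. By Theorem 0.1, a class $C$ of
type (1), (2) or (3) is generated by $C_1$ together with $\sqrt{\SW}$, nothing, or $R_4$ respectively. By Lemma
\ref{cased}, the classes of type (4) are generated by the Toffoli gate and by the Fredkin gate.

Let $C$ be of type (5) or (6), and let $k\ge4$. Define $A'_j=A_j$ for $j\le k$. For $j>k$, define $A'_j=0$ in type
(5) and $A'_j=2^{j-k}A_k$ in type (6). By Theorem \ref{monomial}, the gates of $C$ on at most $k$ qubits generate
the class of the same family with chain $A'$, and finitely many of them suffice. So $C$ is finitely generated
exactly when $A'=A$ for some $k$. This fails precisely in the stated cases. \hs

\begin{thebibliography}{[MLH]}

\bibitem[AGS]{AGS} S. Aaronson, D. Grier, and L. Schaeffer, {\it The classification of reversible bit
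operations}, Proc. ITCS 2017; arXiv:1504.05155.
\bibitem[Am]{Am} M. Amy, M. Crawford, A. Glaudell, M. Macasieb, S. Mendelson, and N. Ross, {\it Catalytic
embeddings of quantum circuits}, arXiv:2305.07720.
\bibitem[BMZ]{BMZ} A. Bouland, L. Man\v{c}inska, and X. Zhang, {\it Complexity classification of two-qubit
commuting Hamiltonians}, Proc. CCC 2016; arXiv:1602.04145.
\bibitem[BSS]{BSS} J. Burkat, S. Strelchuk, and M. Studzi\'nski, {\it The power of power-of-SWAP: postselected
quantum computation with the exchange interaction}, arXiv:2603.28527.
\bibitem[FLW]{FLW} M. Freedman, M. Larsen, and Z. Wang, {\it The two-eigenvalue problem and density of Jones
representation of braid groups}, Comm. Math. Phys. {\bf 228} (2002), 177--199.
\bibitem[GS]{GS} D. Grier and L. Schaeffer, {\it The classification of Clifford gates over qubits}, Quantum
{\bf 6} (2022), 734.
\bibitem[Ha]{Ha} D. K. Harrison, {\it A Grothendieck ring of higher degree forms}, J. Algebra {\bf 35} (1975),
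123--138.
\bibitem[HM]{HM} R. L. Hudson and G. R. Moody, {\it Locally normal symmetric states and an analogue of de
Finetti's theorem}, Z. Wahrsch. Verw. Gebiete {\bf 33} (1976), 343--351.
\bibitem[Iv]{Iv} G. Ivanyos, {\it Deciding universality of quantum gates}, J. Algebra {\bf 310} (2007), 49--56.
\bibitem[Je]{Je} E. Jeandel, {\it Universality in quantum computation}, Proc. ICALP 2004.
\bibitem[Ka]{Ka} N. Katz, {\it Larsen's alternative, moments, and the monodromy of Lefschetz pencils},
Contributions to automorphic forms, geometry, and number theory, Johns Hopkins Univ. Press, 2004.
\bibitem[KFG]{KFG} C. Karamchedu, M. Fox, and D. Gottesman, {\it Bounds on eventually universal quantum gate
sets}, arXiv:2510.09931.
\bibitem[KN]{KN} G. Kempf and L. Ness, {\it The length of vectors in representation spaces}, Lecture Notes in
Math. 732, Springer, 1979, 233--243.
\bibitem[LM]{LM} C. Liu and B. Meng, {\it A dichotomy for exact quantum circuit amplitudes}, arXiv:2611.22899.
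\bibitem[MLH]{MLH} I. Marvian, H. Liu, and A. Hulse, {\it Rotationally invariant circuits: universality with the
exchange interaction and two ancilla qubits}, Phys. Rev. Lett. {\bf 132} (2024), 130201.
\bibitem[MS]{MS} I. Marvian and R. Spekkens, {\it The theory of manipulations of pure state asymmetry I}, New J.
Phys. {\bf 15} (2013), 033001.
\bibitem[Po]{Po} E. Post, The two-valued iterative systems of mathematical logic, Ann. of Math. Studies 5,
Princeton, 1941.
\bibitem[Ra]{Ra} E. Rains, {\it Quantum codes of minimum distance two}, IEEE Trans. Inform. Theory {\bf 45}
(1999), 266--271.
\bibitem[Wl]{Wl} H. Weyl, The classical groups, Princeton, 1939.
\bibitem[Wo]{Wo} S. L. Woronowicz, {\it Tannaka--Krein duality for compact matrix pseudogroups. Twisted $SU(N)$
groups}, Invent. Math. {\bf 93} (1988), 35--76.

\end{thebibliography}
\end{document}
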